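# Central charge and critical exponents of the honeycomb O(n) loop model on the cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1982, Nienhuis predicted the critical point and exponents of the O($n$) loop model on the honeycomb lattice. We prove his predictions for the spinless connectivity operators in their transfer-matrix form, for all $0\le n\le2$ and on both the dilute and dense branches. On a cylinder of circumference $N$, we determine the logarithm of the largest eigenvalue in each standard module up to $o(1/N)$. This gives the free energy, the central charge, the $k$-leg exponents and the nesting exponents. It also shows that macroscopic loops wind around the cylinder with an explicit positive density, including for $0<n<1$.

## 1 Introduction

The conformal description of critical random curves starts from a list of scaling dimensions. A connectivity operator either emits $k$ curves or changes the weight of the loops that surround it. Ikhlef and Morin-Duchesne [1] associate these operators with standard modules of the periodic Temperley-Lieb algebra and define their fusion on the lattice. To pass to the scaling limit, they take the dimension attached to each module from Coulomb gas arguments [2,3]. The recent conformal bootstrap for loop models [4] relies on the same list.

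The list goes back to Nienhuis's study of the O($n$) model on the honeycomb lattice [2]. On a cylinder, it predicts the $1/N$ corrections to the leading eigenvalues of the transfer matrix [5]. Baxter [6] found a Bethe ansatz for this model, from which these corrections were computed in [7,8]. Those computations assume that a particular solution of the Bethe equations exists, that it can be analysed by a continuum approximation, and that it yields the largest eigenvalue.

Rigorous results for this model have concerned special values of $n$, or have been qualitative. For $n=1$, the two branches are the Ising model and site percolation, whose arm exponents are known [9,10]. For $n=0$, the critical point was determined in [11]. For $1\le n\le2$, correlation inequalities give macroscopic loops [12,13], but not their exponents.

Much more is known for the six-vertex and random-cluster models. This includes rigorous Bethe ansatz results [14–16], which are the closest to our methods, and scaling limits [17,18]. That work draws on self-adjointness or positive association. The honeycomb transfer matrix is not self-adjoint, and no positive association is known for $n<1$. To our knowledge, Nienhuis's exponents had not been proved for any non-integer $n$.

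**Summary of the results.** Write $n=-2\cos\pi g$ with $\frac12\le g\le\frac32$. Let $\Lambda_k(N)$ be the growth rate per row of the partition function with $k$ curves running along the cylinder. For $k=0$, winding loops have weight $2\cos\pi e$, and for $k\geq1$ we set $e=0$. Our main result is
$$\log\Lambda_k(N)=Nf-\frac{\pi\sqrt3}{N}\Big(\frac{gk^2}{8}+\frac{e^2}{2g}-\frac1{12}\Big)+o(1/N),\tag{1.1}$$
where $f$ is Baxter's free energy. It gives the central charge $c=1-6(1-g)^2/g$ and the dimensions of the spinless connectivity operators. It also gives the density of winding loops, which agrees with that of the conformal loop ensemble of parameter $4/g$.

The proof has three ingredients.

* A maximum principle bounds the distance between the Bethe roots and their limiting distribution. A sum rule then gives the $1/N$ term.
* At the percolation point, the known arm exponents and a spectral gap force the Bethe eigenvalue to be the largest one.
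* This identity is carried to all other parameters along real algebraic curves of solutions.

**Outline of the paper.** Section 2 defines the model and collects the algebraic facts we use. Section 3 constructs the solutions of the Bethe equations. Section 4 proves (1.1), and Section 5 derives its consequences. Section 6 contains final remarks. Two technical proofs are given in Appendices A and B.

## 2 The O(n) model and its standard modules

### 2.1 Definition of the model

For $g\in[\frac12,\frac32]$, we set
$$\lambda=\frac\pi4(2-g),\qquad n=-2\cos4\lambda,\qquad K=\frac1{2\cos\lambda}=\big(2\pm\sqrt{2-n}\big)^{-1/2}.\tag{2.1}$$
The upper sign corresponds to $g\ge1$, Nienhuis's critical or *dilute* branch. The lower sign gives the *dense* branch.

Draw the honeycomb lattice with one family of edges vertical, and roll it into a cylinder with $N$ hexagons per row. A portion of height $M$ has $N$ vertical half-edges at each end. Mark $k$ of them at each end. A configuration consists of disjoint closed loops and $k$ paths joining the marked half-edges at the bottom to those at the top. Each visited vertex has weight $K$, each contractible loop weight $n$, and each winding loop weight
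$$\tilde n=2\cos\pi e,\qquad 0\le e\le\tfrac12 .$$
Winding loops occur only for $k=0$, and we put $e=0$ for $k\ge1$. We exclude the trivial case $k=n=\tilde n=0$. With $Z_k(N,M)$ the partition function, we define
$$\Lambda_k(N)=\lim_{M\to\infty}Z_k(N,M)^{1/M}.$$

### 2.2 Standard modules and transfer matrices

The module $\mathsf W_{k,z}(N)$ is spanned by link states on a punctured disc with $N$ boundary sites. Each site is vacant, is the end of an arc, or carries one of $k$ defects attached to the puncture. Contractible loops have weight $n$ and winding loops weight $z+z^{-1}$. Joining two defects gives zero, and a defect crossing a fixed seam has weight $z^{\pm1}$. For a fixed set of vacancies, these are the link states of [1], where the module is labelled by $k/2$. We write $z=\mathrm e^{\mathrm i\phi}$, so that the model of Section 2.1 has $\phi=\pi e$.

On a square tile, an arc has *type I* if it joins bottom to right or left to top. It has *type II* if it joins left to bottom or top to right. The tile weights are:

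| tile | weight |
|---|---|
| empty | $\sin2\lambda\sin3\lambda+\sin u\sin(3\lambda-u)$ |
| one arc of type I | $\sin2\lambda\sin(3\lambda-u)$ |
| one arc of type II | $\sin2\lambda\sin u$ |
| one straight segment | $\alpha_0(u)=\sin u\sin(3\lambda-u)$ |
| two arcs of type I | $\alpha_+(u)=\sin(2\lambda-u)\sin(3\lambda-u)$ |
| two arcs of type II | $\alpha_-(u)=\sin u\sin(u-\lambda)$ |

They satisfy the Yang-Baxter equation [19]. Let $T(u)$ be a periodic row of tiles with parameters $u-\xi_1,\dots,u-\xi_N$. The matrices $T(u)$ commute with each other.

For $u=\lambda$, the last tile is absent. After division by $w=2\cos\lambda\sin^22\lambda$, the other weights are $1,K,K^2,K^2,K^2$, and each tile is a pair of honeycomb vertices. The honeycomb transfer matrix is therefore $\mathbf T=w^{-N}T(\lambda)$ with all $\xi_j=0$.

**Proposition 2.1.** *For $N\ge k+3$, the non-negative matrix $\mathbf T$ is primitive, and $\Lambda_k(N)$ is its Perron-Frobenius eigenvalue.*

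*Proof.* The rows made of empty tiles and arcs of type I rotate a link state by one site. This rotation has finite order. Changing one tile composes it with a move on two adjacent sites: creating an arc, joining two ends, or moving an end to a vacancy.

With these moves, every state can be built from a state without arcs. Every state can also be reduced to one, by joining arcs to their neighbours. For $k=0$, the last arc is closed into a loop, which can be chosen contractible or winding. The states without arcs communicate, and each is fixed by a row of vertical segments. Finally, $Z_k(N,M)$ is a matrix element of $\mathbf T^M$. ∎

In particular, $\Lambda_k(N)$ is a simple eigenvalue and depends analytically on the parameters.

### 2.3 Functional relations

Orient the loop segments. Give weights $\mathrm e^{\pm\mathrm i(\pi-4\lambda)/4}$ to left and right quarter turns, and $z^{\pm1}$ to a passage through the seam. Then $T(u)$ becomes the transfer matrix of the Izergin-Korepin vertex model, with spins $s_j\in\{+,0,-\}$ on the edges.

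Summing over the orientations of arcs, with the defects pointing up, intertwines $\mathsf W_{k,z}(N)$ with the sector $\sum_js_j=k$. For each set of vacancies this is the map of [20], which is invertible for generic $n$ and $z$. The two actions thus have the same characteristic polynomials for all parameters.

Put $A_s(u)=\prod_j\alpha_s(u-\xi_j)$. Let $\mathcal P$ be the $(2N+1)$-dimensional space of Laurent polynomials in $\mathrm e^{2\mathrm iu}$ of degree at most $N$. Every joint eigenvalue $\Lambda(u)$ lies in $\mathcal P$ and satisfies
$$\begin{aligned}\Lambda(\xi_j)\Lambda(\xi_j+2\lambda)&=c_j\,\Lambda(\xi_j+\lambda),\\ \Lambda(\xi_j)\Lambda(\xi_j+3\lambda)&=d_j,\\ \lim_{u\to\mathrm i\infty}\Lambda(u)/A_0(u)&=1+z(-\mathrm e^{2\mathrm i\lambda})^k+z^{-1}(-\mathrm e^{2\mathrm i\lambda})^{-k},\end{aligned}\tag{2.2}$$
where
$$c_j=\prod_i\sin(3\lambda-\xi_j+\xi_i)\sin(2\lambda+\xi_j-\xi_i),\qquad d_j=A_+(\xi_j)A_-(\xi_j+3\lambda).$$
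The first two lines are the lowest fusion relations, at the points where the fused transfer matrices drop out [21,22]. They come from the tile having rank three at $u=2\lambda$ and rank one at $u=3\lambda$. The third line holds because the vertex weights become triangular in the horizontal spin as $u\to\mathrm i\infty$.

As $z\to\infty$, only the spin $+$ survives on the seam. Hence $z^{-1}T(u)$ tends to a triangular matrix with diagonal entries
$$\prod_j\alpha_{s_j}(u-\xi_j).\tag{2.3}$$

## 3 Solutions of the Bethe equations

### 3.1 The Bethe equations

For $0<\alpha<\pi$, define
$$\theta_\alpha(x)=2\arctan(\cot\alpha\tanh x),\qquad\Theta=\theta_\lambda-\theta_{2\lambda}.$$
These functions are odd, with $\theta_\lambda(+\infty)=\pi-2\lambda$ and $\Theta(+\infty)=2\lambda$. Put $r=N-k$, and take $\xi_j=\mathrm i\eta_j$ with $\eta_j$ real. We consider the equations
$$\sum_{j=1}^N\theta_\lambda(x_l-\eta_j)+\sum_{m=1}^r\Theta(x_l-x_m)-\phi=\pi(2l-r-1),\qquad l=1,\dots,r.\tag{3.1}$$
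A *real solution* is one with $x_1<\dots<x_r$. Two roots can never coincide, since their equations have different right-hand sides.

With $Q(u)=\prod_l\sin(u-\lambda-\mathrm ix_l)$, the Bethe ansatz expression [6,8] is
$$\mathcal B(u)=(-1)^rzA_+(u)\frac{Q(u+2\lambda)}{Q(u)}+A_0(u)\frac{Q(u-2\lambda)Q(u+\lambda)}{Q(u)Q(u-\lambda)}+(-1)^rz^{-1}A_-(u)\frac{Q(u-3\lambda)}{Q(u-\lambda)}.\tag{3.2}$$
The exponentiated form of (3.1) says that its poles cancel, so $\mathcal B\in\mathcal P$. Direct substitution shows that $\mathcal B$ satisfies (2.2). For $\eta=0$, we write $\Lambda^{\rm B}=w^{-N}\mathcal B(\lambda)$.

**Roots at infinity.** Consider a sequence of real solutions with convergent parameters, along which exactly $j\ge1$ roots tend to $\pm\infty$. Add up their equations. The mutual terms cancel because $\Theta$ is odd, and in the limit we find
$$\phi=\pm(k+j)(\pi-2\lambda).\tag{3.3}$$

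**Wide solutions.** On the dense branch, the value $\phi=\pi-2\lambda$ lies in the physical range for $k=0$, so one root has to pass through infinity. Assume that
$$k=0,\qquad\eta=0,\qquad\tfrac\pi4<\lambda<\tfrac{3\pi}8,\qquad0\le\phi\le\tfrac\pi2 .\tag{3.4}$$
The formula $\theta_\alpha(x)=\pi-2\alpha-2\arg(1-\mathrm e^{-2x-2\mathrm i\alpha})$ and the oddness of $\Theta$ extend (3.1) analytically to all real values of $v=\mathrm e^{-2x_N}$. A *wide solution* has $x_1<\dots<x_{N-1}$ real and $v<0$, that is, $x_N=y+\mathrm i\pi/2$.

In this case $\theta_\lambda(x_N)-\pi+2\lambda$ is a decreasing function of $y$, with limits $4\lambda$ and $0$. The function
$$B(s)=2\lambda-\Theta(x_N-s)$$
decreases from $0$ to $4\lambda-4\pi$, with $B(y)=2\lambda-2\pi$. Its derivatives are $O(\mathrm e^{-2|s-y|})$ for $|s-y|\ge1$. The last equation of (3.1) reads
$$N\big[\theta_\lambda(x_N)-\pi+2\lambda\big]-\sum_{l<N}B(x_l)=\phi-\pi+2\lambda .\tag{3.5}$$
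Its left side is positive, so wide solutions require $\phi>\pi-2\lambda$. For real solutions we set $B=0$.

### 3.2 The convex range

Let $\mathcal D$ be the connected set of parameters with $\frac\pi4\le\lambda<\frac\pi2$, $|\phi|<(k+1)(\pi-2\lambda)$ and $\eta\in\mathbb R^N$.

**Proposition 3.1.** *On $\mathcal D$, the equations (3.1) have a unique real solution. Its Jacobian is invertible, it is analytic in the parameters, and $\mathcal B(u)$ is an eigenvalue of $T(u)$ for every $u$.*

*Proof.* We follow the convexity argument of Yang and Yang [14]. On $\mathcal D$, both $\theta_\lambda$ and $\Theta$ are increasing. The Jacobian of (3.1) is then a positive diagonal matrix plus a graph Laplacian, at every point of $\mathbb R^r$. This gives uniqueness and non-degeneracy.

The set of parameters for which a real solution exists is therefore open, and it is closed by (3.3). Appendix A exhibits a non-empty open subset of $\mathcal D$ on which the solution exists and $\det(T(u)-\mathcal B(u))=0$. This identity extends to $\mathcal D$ by analyticity. ∎

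### 3.3 Continuation beyond the convex range

Outside $\mathcal D$ we do not prove uniqueness. We instead follow a curve of solutions, as in analytic bifurcation theory [23].

**Proposition 3.2.** *Let $\eta=0$. The solution of Proposition 3.1 extends to a real-analytic arc of solutions in each of the following cases.*

*(i) For fixed $|\phi|<\pi/2$, from $\lambda=\pi/4$ to any $\lambda_1\in(\frac\pi8,\frac\pi4)$, through real solutions.*

*(ii) For $k=0$ and fixed $\lambda\in(\frac\pi4,\frac{3\pi}8)$, from $\phi=0$ to $\phi=\pi/2$, through real solutions, wide solutions and solutions with $v=0$.*

*Proof.* We first check that the solution set over the parameter interval is compact. In case (i), this follows from (3.3).

In case (ii), we use the coordinates $(x_1,\dots,x_{N-1},v)$ and note that $\phi<2(\pi-2\lambda)$. For $v>0$, equation (3.3) only allows $v\to0$. For $v\le0$, equation (3.5) bounds $y$ from below, and the argument for (3.3) bounds $x_1$ from below. The equation with $l=N-1$ gives
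$$B(x_{N-1})\ge6\lambda+\phi-3\pi>B(+\infty)+\pi,$$
so $x_{N-1}-y$ is bounded above. If $x_{N-1}\to+\infty$, the last root therefore escapes too. Adding the equations of the $j\ge2$ escaping roots gives $\phi=j(\pi-2\lambda)$, which is impossible.

In both cases, the exponentiated equations are real polynomial equations in the $\mathrm e^{-2x_l}$ and in $\tan\lambda$ or $\tan(\phi/2)$. The starting point is non-degenerate, so it is a smooth point of an irreducible real algebraic curve. The real locus of the normalisation of the projective closure of this curve is a union of analytic circles.

Follow the circle through the starting point, into the parameter interval. By continuity and compactness, the moving point remains a solution of (3.1) of the stated type until the parameter reaches an end of the interval. This must happen, because the circle closes up.

The end reached cannot be the initial one. There the solution is unique, since $\phi=0$ admits no solution with $v\le0$. The circle returns to that solution from outside the interval. The other end is therefore reached. ∎

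## 4 The leading eigenvalues

The main result is the following theorem.

**Theorem 1.** *Fix $k\ge0$. As $N\to\infty$, uniformly in $g\in[\frac12,\frac32]$ and in $e$,*
$$\log\Lambda_k(N)=Nf-\frac{\pi\sqrt3}{N}\Big(\frac{gk^2}{8}+\frac{e^2}{2g}-\frac1{12}\Big)+o(1/N),\tag{4.1}$$
*where*
$$f=2\log K+\int_{-\infty}^{\infty}\frac{\sinh\big((\frac\pi2-\lambda)s\big)\sinh\lambda s}{s\,\sinh\frac{\pi s}2\,(2\cosh\lambda s-1)}\,\mathrm ds .\tag{4.2}$$

Two values of $f$ follow from the integral
$$\int_{\mathbb R}\frac{\sinh as\sinh bs}{s\sinh cs}\,\mathrm ds=\log\frac{\cos(\pi(a-b)/2c)}{\cos(\pi(a+b)/2c)} .$$
We find $f=\log2$ for percolation ($g=\frac23$) and $f=0$ for self-avoiding walks ($g=\frac32$).

### 4.1 Asymptotics of the Bethe eigenvalue

**Proposition 4.1.** *Fix $k$, and let $\eta=0$, $\frac\pi8<\lambda<\frac{3\pi}8$ and $0\le\phi=\pi e\le\frac\pi2$. Uniformly over these parameters and over all real or wide solutions, $\log|\Lambda^{\rm B}|$ is given by the right side of (4.1).*

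We divide the proof into five steps. Constants depend only on $k$.

**The limiting distribution.** Put $\kappa=\Theta'/2\pi$. Its integral is $2\lambda/\pi=1-g/2$. We claim that
$$\|\kappa\|_{L^1}\le\tfrac45 .\tag{4.3}$$
For $\lambda\ge\pi/4$ we have $\kappa\ge0$, and the norm is at most $\frac34$. For $\lambda<\pi/4$, the formula $\theta_\alpha'=\sin2\alpha/(\sinh^2x+\sin^2\alpha)$ gives
$$\frac{\theta'_\lambda}{\theta'_{2\lambda}}\ge\frac1{2\cos2\lambda}\ge\frac1{\sqrt2}.$$
The negative part of $\kappa$ then has mass at most $\frac12(1-2^{-1/2})$, which proves (4.3).

Let $\ell(x)=\log|\sin(2\lambda-\mathrm ix)/\sinh x|$, and define $\varrho$ and $\varepsilon$ by
$$\varrho-\kappa*\varrho=\theta_\lambda'/2\pi,\qquad\varepsilon-\kappa*\varepsilon=\ell .$$
The Fourier transform of $\theta'_\alpha/2\pi$ is $a_\alpha(s)=\sinh((\frac\pi2-\alpha)s)/\sinh\frac{\pi s}2$. It follows that
$$1-\hat\kappa=a_\lambda\,(2\cosh\lambda s-1),\qquad\hat\ell=2\pi a_\lambda\,\frac{\sinh\lambda s}{s}.$$
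With $\sigma=\pi/(3\lambda)$, inversion gives
$$\varrho(x)=\frac{2}{\sqrt3\,\lambda}\,\frac{\cosh\sigma x}{2\cosh2\sigma x+1},\qquad\varepsilon(x)=\frac12\log\frac{(\cosh\sigma x+1)(2\cosh\sigma x+1)}{(\cosh\sigma x-1)(2\cosh\sigma x-1)}.$$
Parseval's identity gives $f=2\log K+\int\ell\varrho$.

Set $P(x)=2\pi\int_0^x\varrho$, so that $P=\theta_\lambda+\Theta*\varrho$ and $P(\pm\infty)=\pm\pi$. As $x\to+\infty$,
$$\varepsilon=\tfrac{\sqrt3}2(\pi-P)+O(\mathrm e^{-3\sigma x}),\tag{4.4}$$
and this expansion can be differentiated.

**A uniform bound on the roots.** Let $\mathcal N(x)$ be the number of real roots in $(-\infty,x]$. Define
$$Z(x)=N\theta_\lambda(x)+\sum_m\Theta(x-x_m)-\phi,\qquad S=Z-2\pi\mathcal N+\pi r,$$
$$D=2\pi\mathcal N-\pi r-NP,\qquad\zeta=Z-NP=S+D .$$
By (3.1), $S$ jumps from $\pi$ to $-\pi$ at each real root. We have $D(-\infty)=\pi k$. Also $D(+\infty)=-\pi k$ for a real solution, and $D(+\infty)=-2\pi$ for a wide one. In both cases, integration by parts gives
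$$\zeta=-\phi+\kappa*D+B .\tag{4.5}$$

Between roots, $D$ is decreasing. Its supremum norm is therefore reached at infinity, or on one side of a root, where $|D|\le|\zeta|+\pi$. Hence $\|D\|_\infty\le\frac45\|D\|_\infty+C$. We conclude that $D$, $\zeta$ and $S$ are bounded uniformly in $N$.

Put $t_N=\sigma^{-1}\log N$. For a wide solution, define
$$p=\theta_\lambda(x_N)-\pi+2\lambda-\int B\varrho .$$
Equation (3.5) becomes
$$Np=\phi-\pi+2\lambda+\frac1{2\pi}\int B\,\mathrm dD .\tag{4.6}$$
The right side is bounded, whereas $p\ge\pi\int_y^\infty\varrho$. Thus $y\ge t_N-C$. For a real solution we set $p=0$.

**Oscillations in the bulk.** By (4.5), all derivatives of $\zeta$ are bounded on $|x|\le\frac45t_N$. On this interval $Z'\asymp N\varrho\ge cN^{1/5}$, and the higher derivatives of $Z$ are $O(N\varrho)$. For $|x|\le\frac34t_N$, it follows that $S$ is the reduction of $Z+\pi r$ to $[-\pi,\pi)$.

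Let $F$ be bounded and $2\pi$-periodic with mean zero. Let $\psi$ be supported in $|x|\le\frac34t_N$, with uniformly bounded derivatives. Repeated integration by parts, using periodic primitives of $F$, gives
$$\int\psi(x)F(S(x))\,\mathrm dx=O(N^{-\infty}).\tag{4.7}$$
In particular, $S\to0$ in the weak-$*$ sense. Now (4.5) reads $D-\kappa*D=-\phi+B-S$, and $B\to0$ locally. The Neumann series converges by (4.3), and yields
$$D\to D_0\ \text{ weak-}*,\qquad\zeta\to D_0\ \text{ locally uniformly},\qquad D_0=-2\phi/g .\tag{4.8}$$

**The eigenvalue.** Suppose first that no root is zero. At $u=\lambda$, the third term of (3.2) vanishes and the ratio of the second to the first is $\mathrm e^{\mathrm iS(0)}$. Therefore
$$\log|\Lambda^{\rm B}|=2N\log K+\sum_m\ell(x_m)+\log|1+\mathrm e^{\mathrm iS(0)}| .$$
The real roots contribute $N\int\ell\varrho+\frac1{2\pi}\int\ell\,\mathrm dD$. By (4.5),
$$\int\ell\,\mathrm dD=\int\varepsilon\,\mathrm d(D-\kappa*D)=\int\varepsilon\,\mathrm dB+\mathrm{p.v.}\!\int\varepsilon'S\,\mathrm dx .$$

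Near the origin, $\varepsilon'+1/x$ is smooth. Let $\psi$ be a smooth cutoff equal to $1$ there. Taking $Z$ as the integration variable, we get
$$\mathrm{p.v.}\!\int\frac{\psi}{x}\,\mathrm e^{\mathrm ijS}\,\mathrm dx=\mathrm i\pi\,\mathrm e^{\mathrm ijS(0)}+O((jN)^{-\infty}),\qquad j\ge1 .$$
The Fourier series $S=2\sum_{j\ge1}(-1)^{j-1}\sin(jS)/j$ then gives
$$\frac1{2\pi}\,\mathrm{p.v.}\!\int\psi\,\varepsilon'S\,\mathrm dx=-\log|1+\mathrm e^{\mathrm iS(0)}|+O(N^{-\infty}).$$
This cancels the last term in $\log|\Lambda^{\rm B}|$.

By (4.7), the rest of the region $|x|\le\frac12t_N$ is negligible, after a smooth cutoff. Beyond it, (4.4) lets us replace $\varepsilon'$ by $\mp\frac{\sqrt3}2P'$ for $\pm x>0$, with an error $O(N^{-3/2})$.

For a wide solution, we have $\sigma<\frac43$ and $3\sigma>2$, so $\mathrm e^{-2y}=O(N^{-3/2})$. Both $\ell(x_N)$ and $\theta_\lambda(x_N)-\pi+2\lambda$ are of this order. Since $\int B\varrho=\frac1{2\pi}\int(\pi-P)\,\mathrm dB$, equation (4.4) gives
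$$\ell(x_N)+\frac1{2\pi}\int\varepsilon\,\mathrm dB=-\frac{\sqrt3}2\,p+O(N^{-3/2}).$$

Let $\chi$ be a smooth function equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$. We have shown that
$$\log|\Lambda^{\rm B}|=Nf-\frac{\sqrt3}{4\pi N}(J_++J_-)+O(N^{-3/2}),\tag{4.9}$$
where
$$J_+=N\int\chi S\,\mathrm dP+2\pi Np,\qquad J_-=-N\int(1-\chi)S\,\mathrm dP .$$
If a root is zero, we repeat the computation at $u=\lambda+\mathrm ix_0$ and let $x_0\to0$. The errors are uniform in $x_0$, so (4.9) still holds.

**The sum rule.** This step is a real-variable form of the dilogarithm trick of [24,25]. A subscript $\infty$ denotes the value at $+\infty$.

The function $S^2$ is continuous across the roots, and $\mathrm d(S^2/2)=S\,\mathrm dZ$. The mean of $S^2/2$ over a period is $\pi^2/6$. Integration by parts and (4.7) give
$$\int\chi S\,\mathrm dZ=\tfrac12S_\infty^2-\tfrac{\pi^2}6+o(1).$$
Since $N\,\mathrm dP=\mathrm dZ-\mathrm d\zeta$, it remains to compute
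$$\int\chi S\,\mathrm d\zeta=\int\chi\zeta\,\mathrm d\zeta-\int\chi D\,(\kappa'*D)\,\mathrm dx-\int\chi D\,\mathrm dB .$$
The first term is $\frac12(\zeta_\infty^2-D_0^2)+o(1)$ by (4.8). In the last term, $\chi$ can be dropped with an error $o(1)$.

In the middle term, replace $\chi$ by $\chi_L=\chi-\chi(\cdot-L)$. As $\kappa'$ is odd, the integral equals
$$\frac12\iint\big(\chi_L(x)-\chi_L(s)\big)\,\kappa'(x-s)\,D(x)D(s)\,\mathrm dx\,\mathrm ds .$$
The kernel $(\chi(x)-\chi(s))\kappa'(x-s)$ is integrable on $\mathbb R^2$, with integral $-\int\kappa=-2\lambda/\pi$. Let $L\to\infty$ and then apply (4.8). The result is $\frac\lambda\pi(D_\infty^2-D_0^2)+o(1)$.

Collecting these terms, we obtain
$$N\int\chi S\,\mathrm dP=\frac{S_\infty^2-\zeta_\infty^2}2+\frac\lambda\pi D_\infty^2+\frac{\phi^2}g-\frac{\pi^2}6+\int D\,\mathrm dB+o(1).\tag{4.10}$$
For a real solution,
$$D_\infty=-\pi k,\qquad\zeta_\infty=-\phi-2\lambda k,\qquad S_\infty=-\phi+\tfrac12\pi gk .$$
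For a wide solution,
$$D_\infty=-2\pi,\qquad\zeta_\infty=-\phi-4\pi,\qquad S_\infty=-\phi-2\pi,$$
and integrating by parts in (4.6) gives
$$\int D\,\mathrm dB=2\pi\phi+6\pi^2-4\pi\lambda-2\pi Np .$$
In both cases, (4.10) reduces to the upper sign in
$$J_\pm=\frac{(\phi\mp\pi gk/2)^2}{g}-\frac{\pi^2}6+o(1).$$
The lower sign follows from the same computation on the left half-line, where $B$ is negligible. Substituting in (4.9) proves Proposition 4.1. ∎

### 4.2 Identification with the largest eigenvalue

Put $X_0=0$ and $X_k=(k^2-1)/12$ for $k\ge1$. The next proposition is proved in Appendix B.

**Proposition 4.2.** *Let $g=\frac23$ and $\tilde n=1$, and fix $k$. For each $N$, let $\mu_N$ be an eigenvalue of $2^{-N}\mathbf T$, real if $k\ge2$. Suppose that $N\log|\mu_N|\to-\pi\sqrt3\,X_k$. Then $\mu_N$ is the Perron-Frobenius eigenvalue for all large $N$.*

**End of the proof of Theorem 1.** Take $\lambda=\pi/3$ and $\eta=0$.

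For $k\ge1$, set $\phi=0$. By uniqueness, the real solution is symmetric under $x\mapsto-x$, so $\Lambda^{\rm B}$ is real. It is an eigenvalue of $\mathbf T$ by Proposition 3.1. Propositions 4.1 and 4.2 then show that $\Lambda^{\rm B}=\Lambda_k(N)$ for all large $N$.

For $k=0$, the percolation value $\phi=\pi/3$ lies on the boundary of $\mathcal D$. Proposition 4.1 is uniform in $\phi$, so the same argument applies to every limit point of $\Lambda^{\rm B}$ as $\phi\uparrow\pi/3$. Hence $\Lambda^{\rm B}\to\Lambda_0(N)$ in this limit.

Now fix such an $N$. The eigenvalue $\Lambda_k(N)$ is simple, and $\Lambda^{\rm B}$ is an eigenvalue throughout $\mathcal D$. The two therefore agree for all nearby physical parameters in $\mathcal D$. Both are analytic, so they agree on the whole physical part of $\mathcal D$ with $\lambda<3\pi/8$. For the same reason, they agree along the arcs of Proposition 3.2.

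Consequently, for a dense set of physical parameters, $\Lambda_k(N)$ equals $\Lambda^{\rm B}$ for some real or wide solution. Proposition 4.1 gives (4.1) uniformly on this set. The spectral radius is continuous, so (4.1) extends to the remaining parameters. ∎

## 5 Connectivity operators and macroscopic loops

We use the notation
$$c=1-\frac{6(1-g)^2}g,\qquad h_{r,s}=\frac{(r-gs)^2-(1-g)^2}{4g}.$$
For $n>0$, let $\Lambda_*(N)$ be the value of $\Lambda_0(N)$ when all loops have weight $n$, that is, for $e=|1-g|$. A row has height $\sqrt3/2$, so the conformal map from the cylinder to the plane turns it into a dilation by $\mathrm e^{\pi\sqrt3/N}$. Theorem 1 gives the following result.

**Corollary 5.1.** *For $0<n\le2$, on both branches,*
$$\log\Lambda_*(N)=Nf+\frac{\pi\sqrt3}{12N}\,c+o(1/N),$$
$$\lim_{N\to\infty}\frac N{\pi\sqrt3}\log\frac{\Lambda_*(N)}{\Lambda_k(N)}=\begin{cases}2h_{0,k/2}=\dfrac{gk^2}8-\dfrac{(1-g)^2}{2g},&k\ge1,\\[3mm]2h_{e,0}=\dfrac{e^2-(1-g)^2}{2g},&k=0.\end{cases}$$

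These are Nienhuis's exponents. They are also the dimensions assigned in [1] to the connectivity operators $\mathcal O_{k/2,1}$ and $\mathcal O_{0,z}$.

The case $e=\frac12$ governs the probability that no loop winds around a long cylinder. For $g=\frac32$, Theorem 1 shows that $k$ mutually avoiding walks decay along the cylinder with the exponent $(9k^2-4)/48$.

**Corollary 5.2.** *Let $\mathcal L$ be the number of winding loops for $k=0$ and $\tilde n=n$. For $0<n<2$, on both branches,*
$$\lim_{N\to\infty}\lim_{M\to\infty}\frac NM\,\mathbb E[\mathcal L]=\sqrt3\;\frac{1-g}{g}\,\cot\big(\pi(1-g)\big)>0 .\tag{5.1}$$
*For $n=2$, the lower limit in $N$ is at least $\sqrt3/\pi$.*

*Proof.* The function $\log Z_0(N,M)$ is convex in $\log\tilde n$, and its derivative is $\mathbb E[\mathcal L]$. Derivatives of convex functions converge at the interior points where the limit is differentiable.

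Apply this first as $M\to\infty$, using Proposition 2.1. Then apply it to $N(\log\Lambda_0(N)-Nf)$ as $N\to\infty$, using Theorem 1. Since $\tilde n\,\partial e/\partial\tilde n=-\cot(\pi e)/\pi$, we obtain (5.1). At the endpoint $\tilde n=2$, convexity gives the one-sided bound. ∎

After division by $\pi\sqrt3$, the right side of (5.1) is the mean number of loops surrounding a point per unit logarithmic scale in the conformal loop ensemble of parameter $4/g$ [26]. To our knowledge, a positive density of macroscopic loops at Nienhuis's point was not known for $0<n<1$, even qualitatively.

## 6 Conclusion

We have proved that the leading eigenvalues of the honeycomb O($n$) model are governed by the predicted central charge and scaling dimensions, for all $0\le n\le2$. The argument needs positivity of the Boltzmann weights, but neither self-adjointness nor correlation inequalities. Conformal invariance is used at a single parameter value, where it is a theorem, and integrability carries the information to all other values.

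The result has two limitations. First, it concerns exponents on the cylinder. Converting them into exponents of planar correlation functions requires conformal invariance at general $n$, which we do not prove. Second, it concerns only the leading eigenvalue of each module. The operator product expansions proposed in [1] involve the subleading spectrum and operators with spin, and these remain open for this model at general $n$.

The method should apply to other integrable loop models with positive weights, provided that their leading state can be identified at one point.

## A The Bethe expression is an eigenvalue

Take $\lambda\in(\frac\pi4,\frac\pi3)$, and take each $\eta_j$ close to $jR$, with $R$ large. Put
$$y_l=x_l-\eta_l,\qquad\tau=z^{-1}\mathrm e^{-\mathrm ik(\pi-2\lambda)}.$$
For bounded $y_l$, equation (3.1) reads $\theta_\lambda(y_l)=\phi+k(\pi-2\lambda)+O(\mathrm e^{-R})$. Its exponentiated form is
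$$\frac{\sin(\lambda-\mathrm iy_l)}{\sin(\lambda+\mathrm iy_l)}=\tau\,\big(1+O(\mathrm e^{-R})\big).$$
For $\tau\in[0,1]$, the limiting equation has a simple root on the segment from $-\mathrm i\lambda$ to $0$. For large $R$, the implicit function theorem thus gives a solution analytic in $\tau$ near $[0,1]$. For real $\phi$ near $-k(\pi-2\lambda)$, it is a real solution of (3.1), with parameters in $\mathcal D$.

As $\tau\to0$, we have $y_l\to-\mathrm i\lambda$, and (3.2) gives
$$z^{-1}\mathcal B(u)\to L_0(u)=\prod_{j\le r}\alpha_0(u-\xi_j)\prod_{j>r}\alpha_+(u-\xi_j).$$
By (2.3), some joint eigenvalue of $z^{-1}T(u)$ in the sector $k$ has the same limit. We show that the two functions coincide for large $|z|$.

Let $L$ be either of them, and write $L_j^{(m)}=L(\xi_j+m\lambda)$. The relations (2.2) imply
$$L_j^{(0)}=\frac{c_jL_j^{(1)}}{zL_j^{(2)}},\qquad L_j^{(3)}=\frac{d_jL_j^{(2)}}{z\,c_jL_j^{(1)}}\qquad(j\le r),$$
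$$L_j^{(2)}=\frac{c_jL_j^{(1)}}{zL_j^{(0)}},\qquad L_j^{(3)}=\frac{d_j}{z^2L_j^{(0)}}\qquad(j>r).$$
They also prescribe the leading coefficient of $L$ as a polynomial in $z^{-1}$. The denominators are non-zero at $L=L_0$.

The left sides are the values of $L$ at $2N$ points that are distinct modulo $\pi$. Together with the leading coefficient, they form a system of linear coordinates on $\mathcal P$. By the implicit function theorem at $z^{-1}=0$, the equations have a unique solution near $L_0$.

Hence $\mathcal B$ is an eigenvalue for small $\tau$. Analytic continuation along $[0,1]$ proves the same on an open subset of $\mathcal D$. ∎

## B The spectral gap at the percolation point

For $g=\frac23$ we have $K=n=\tilde n=1$. Colour the hexagons black or white independently, with probability $\frac12$. The loops are the interfaces between colours. For odd $k$, the colours are exchanged across the seam.

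The matrix $2^{-N}\mathbf T$ is then the kernel of a Markov chain on link states. The chain adds one row of hexagons and is killed when two defects join. Let $\mathsf P$ be this kernel acting on functions, and let $\rho$ be its Perron-Frobenius eigenvalue.

**Results from percolation theory.** We use three facts.

* Russo-Seymour-Welsh estimates: a corridor of bounded aspect ratio is crossed by a prescribed colour with probability bounded below.
* In a half-plane, three disjoint arms join the scales $\delta R$ and $R$ with probability $O(\delta^2)$; see [27].
* For $j\ge2$, consider $j$ disjoint monochromatic crossings, not all of one colour, of an annulus whose radii have ratio $\mathrm e^L$. In the scaling limit, their probability is $\mathrm e^{-L(X_j+o(1))}$ as $L\to\infty$ [10].

The last statement also holds on the cylinder. Indeed, the scaling limit is conformally invariant in simply connected domains [9,28], and arm events pass to the limit [29, Section 2.4]. The limit is also determined by its restrictions to the two sides of a smooth cut [30]. One can therefore cut the cylinder into two rectangles and apply the exponential map to each.

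Consider a slab of $M$ rows, with $M$ even and $M/N\to t$. Let $\mathcal A_j$ be the event that at least $j$ interfaces cross it. For $j\ge2$ with $j\equiv k$ modulo $2$, we claim that
$$\limsup_{N\to\infty}\mathbb P(\mathcal A_j)\le\mathrm e^{-\pi\sqrt3\,t\,(X_j+o(1))},\qquad t\to\infty.\tag{B.1}$$
For even $j$ this is immediate. For odd $j$, we use colour switching [31].

Explore the interfaces issuing from the bottom row, one after another, until one crosses. On $\mathcal A_j$, the explored region contains two crossings of opposite colours, and $j-2$ further crossings avoid it. Neither this region nor its complement winds around the cylinder, so the exchange at the seam can be undone in each of them. This maps $\mathcal A_j$, preserving probabilities, into the $j$-arm event of the periodic cylinder.

**The cases $k=0,1$.** Here the chain is never killed. If exactly $k$ interfaces cross the slab, the final link state does not depend on the initial one. By (B.1), this has probability at least $\frac12$ for large $t$ and $N$. Every eigenvalue $\mu\ne1$ therefore satisfies $|\mu|^M\le\frac12$, which proves Proposition 4.2 in these cases.

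**Good slabs.** Let $k\ge2$, and write $\mu=\mu_N$. Survival through the slab implies $\mathcal A_k$, so $|\mu|^M\le\rho^M\le\mathbb P(\mathcal A_k)$. By (B.1) and the hypothesis on $\mu$, both $N\log\rho$ and $N\log|\mu|$ tend to $-\pi\sqrt3X_k$.

Call the slab *good at the top* if exactly $k$ interfaces cross it, and their top endpoints are at mutual distances at least $\delta N$. Define *good at the bottom* in the same way. The three-arm bound and a union bound show that the separation fails with probability $O(\delta)$.

Choose $t$ large, using (B.1) with $j=k+2$, and then choose $\delta$ small. For all large $N$, the probability that $\mathcal A_k$ holds but the slab is not good at a given end is then at most $\frac12\mu^M$.

When exactly $k$ interfaces cross, the slab alone determines the final link state of a surviving chain. Let $\beta$ be the sub-probability law of this state on the event that the slab is good at the bottom. Let $G(s)$ be the probability that the chain started at $s$ survives and that the slab is good at the top. For every function $\psi\ge0$,
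$$\mathsf P^M\psi\le\beta(\psi)+\tfrac12\mu^M\|\psi\|_\infty,\qquad G\ge\mathsf P^M1-\tfrac12\mu^M.\tag{B.2}$$

**Gluing.** Put $H=2M+2N$. We claim that there is $a>0$, independent of $N$, such that
$$\mathsf P^H\psi\ge a\,G\,\beta(\psi)\qquad\text{for all }\psi\ge0.\tag{B.3}$$
The argument is the coupling through faces of [29,32]. Take two slabs separated by $2N$ rows. In the lower slab, reveal the bottom row and all interfaces issuing from it. In the upper slab, do the same from the top row. This determines the events that define $G$ and $\beta$, as well as the final link state.

Suppose both events hold. Between two consecutive crossing interfaces, the unrevealed region is bordered by a monochromatic path, which we call a face. Each slab has $k$ faces of alternating colours, and their endpoints are separated by at least $\delta N$.

Choose $k$ disjoint corridors of width comparable to $\delta N$. Each runs through both slabs and passes between the endpoints of a lower face and of an upper face of the same colour. Fill the revealed hexagons in the corridors with independent colours. By the Russo-Seymour-Welsh estimates, all corridors are crossed by their respective colours with probability at least some $a>0$.

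Each such crossing contains a path of unrevealed hexagons joining the two faces. These $k$ paths force the lower crossing interfaces to connect to the upper ones, so the defects survive. This proves (B.3).

**End of the proof of Proposition 4.2.** Suppose that $\mu\ne\rho$ along a sequence of sizes. Let $\psi$ be a real eigenfunction with eigenvalue $\mu$. Let $\nu$ be the probability measure with $\nu\mathsf P=\rho\nu$. Then $\nu(\psi)=0$, so we can normalise the positive and negative parts of $\psi$ by $\nu(\psi_\pm)=1$.

Since $M$ is even, we have $\mu^M\psi_\pm\le\mathsf P^M\psi_\pm$. Taking supremum norms in (B.2) gives
$$\beta(\psi_\pm)\ge\tfrac12\mu^M\|\psi_\pm\|_\infty\ge\tfrac12\mu^M .$$
The second inequality in (B.2) gives $\nu(G)\ge\frac12\mu^M$. By (B.3),
$$\mu^H|\psi|=|\mathsf P^H\psi_+-\mathsf P^H\psi_-|\le\mathsf P^H|\psi|-a\,\mu^MG .$$
Integrating against $\nu$, we find $\rho^H-\mu^H\ge\frac a4\mu^{2M}$. The left side tends to zero, while the right side has a positive limit. This contradiction completes the proof. ∎
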